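# Bloch's conjecture over abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized Bloch conjecture on zero-cycles for every smooth projective complex $n$-fold of Albanese dimension at least $n-1$. On such a variety, a finite-order automorphism that acts trivially on holomorphic forms acts trivially on $\mathrm{CH}_0$. We also prove Grothendieck's generalized Hodge conjecture for all irregular threefolds with $p_g=0$, and the Hodge conjecture for fourfolds with $p_g=0$ and Albanese dimension at least two. The proofs use the Chen–Jiang decomposition to produce rational equivalences.

## 1. Introduction

Let $X$ be a smooth connected projective complex variety of dimension $n\ge2$. Chow groups and cohomology have rational coefficients unless stated otherwise. The *Albanese dimension* of $X$ is the dimension of the image of its Albanese map.

We consider three standard conjectures. The first two are forms of the generalized Bloch conjecture, and the third is a case of Grothendieck's generalized Hodge conjecture; see [V1, Ch. 11].

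* **(B1)** If $H^{i,0}(X)=0$ for all $i>r$, then $\mathrm{CH}_0(X)$ is supported on a closed subset of dimension at most $r$.
* **(B2)** A correspondence $\Gamma\in \mathrm{CH}_n(X\times X)$ that kills all holomorphic forms acts nilpotently on $\mathrm{CH}_0(X)$. On a surface, a correspondence that kills $H^{2,0}$ kills the Albanese kernel.
* **(G)** If $p_g(X)=0$, then $H^n(X)$ is supported on a divisor.

### Previous results

For surfaces not of general type, (B1) is due to Bloch–Kas–Lieberman [BKL]. A recent preprint [O] gives a proof for all surfaces; see also the announcement [Gu]. These results concern the diagonal of a surface with $p_g=0$.

For surfaces with $p_g>0$, (B2) is open even for finite-order automorphisms. The main known cases for such automorphisms are:

* surfaces with finite-dimensional motive [Ki];
* K3 surfaces [V2, Huy], with [CL] treating infinite order;
* surfaces of Kodaira dimension one, and genus two fibrations with $\chi(\mathcal O)\ge5$, with some exceptions (Du–Liu [DL1, DL2]).

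In higher dimension, the known cases come from special geometry. Examples are rationally connected varieties, Kummer varieties [BS], Fano varieties of lines on cubic fourfolds [Fu], and quotients of multiple double covers [Hu]. Statement (G) is known when $\mathrm{CH}_0(X)$ is supported on a divisor [BS], for instance when $X$ is uniruled. It is open for threefolds in general.

### New results

Let $a:X\to A$ be a nonconstant morphism to an abelian variety, and put $m=\dim a(X)$. Let $f:X\dashrightarrow Y$ be the map to a smooth projective model of the Stein factorization of $a$. We use the following condition.

> **(R)** For every connected component $F$ of a general fibre of $a$, the Albanese map $\mathrm{CH}_0(F)_{\deg 0}\to \mathrm{Alb}(F)\otimes\mathbb Q$ is injective.

Condition (R) is automatic when $m\ge n-1$.

**Theorem A.** *Let $\Gamma$ be an $n$-cycle on $X\times X$ supported on $X\times_AX$.*

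1. *If $\Gamma^*H^{m,0}(X)=0$, then $f_*\Gamma_*=0$ on $\mathrm{CH}_0(X)$.*
2. *If (R) holds and $\Gamma^*H^{m+1,0}(X)=0$, then $\Gamma_*$ vanishes on $\ker(f_*:\mathrm{CH}_0(X)\to \mathrm{CH}_0(Y))$.*

*Under both hypotheses, $\Gamma_*^2=0$ on $\mathrm{CH}_0(X)$.*

**Theorem B.** *Conjecture (B1) holds for $X$ whenever some $a$ satisfies (R). In particular, it holds for every $n$-fold of Albanese dimension at least $n-1$.*

**Theorem C.**

1. *Suppose $X$ has Albanese dimension $m\geq n-1$. A finite-order automorphism acting trivially on $H^{1,0}$, $H^{m,0}$ and $H^{m+1,0}$ acts trivially on the integral Chow group of zero-cycles.*
2. *Let $g:X\to X'$ be a generically finite surjective morphism, where $X'$ is smooth projective of Albanese dimension $m\ge n-1$. If $h^{i,0}(X)=h^{i,0}(X')$ for all $i\ge m$, then $g_*:\mathrm{CH}_0(X)\to\mathrm{CH}_0(X')$ is an isomorphism.*
3. *Let $\sigma$ be a finite-order automorphism of a surface. If $\sigma$ acts trivially on $H^{2,0}$ and fixes a nonzero holomorphic one-form, then it acts trivially on the integral Albanese kernel.*

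Thus in maximal Albanese dimension the single equality $p_g(X)=p_g(X')$ forces $\mathrm{CH}_0(X)\cong\mathrm{CH}_0(X')$. Part (1) also extends the result of [DL2] on automorphisms acting trivially on $H^*(\mathcal O)$ to all irregular surfaces of general type.

**Theorem D.** *Statement (G) holds for every $n$-fold of Albanese dimension at least $n-2$. Consequently:*

1. *the generalized Hodge conjecture holds for every threefold with $q>0$ and $p_g=0$;*
2. *the Hodge conjecture holds for every fourfold with $p_g=0$ and Albanese dimension at least two.*

To my knowledge these theorems are new, apart from their classical overlap with [BKL] and the Lefschetz theorem when $n=2$. They assume nothing about Kodaira dimension or finite-dimensionality of motives, and they do not use [O]. Combined with [O], they also give (B1) for all threefolds with $q\ge2$ (Corollary 5.1). Correspondences that are not relative to an abelian variety are not covered.

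### Method

The starting point is an idea of Jiang–Liu–Zhao [JLZ, §3], who use it to bound groups of numerically trivial automorphisms. If a finite group acts over $A$ and fixes $H^0(\omega_X)$, then the non-invariant summand of $a_*\omega_X$ has no sections. The Chen–Jiang decomposition [CJ, PPS] forces this summand to consist of nontrivially twisted pullbacks from quotients of $A$.

We apply this to each simple variation of Hodge structure in the image of a correspondence. Such a variation turns out to have finite monodromy, with no invariants, along the cosets of an abelian subvariety. We then average over torsion translations, much as [BKL] do for surfaces with $q=1$. Different summands may require different abelian subvarieties, so $a$ need not be isotrivial in any direction (§7).

## 2. Set-up

Put $Z=a(X)$ and $d=n-m$. Let $U\subset Z$ be a smooth affine dense open subset over which $a$ is smooth. Write $X_U=a^{-1}(U)$ and $X_z=a^{-1}(z)$, and put
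$$R^i=R^ia_*\mathbb Q|_U .$$
The Stein factorization is $X_U\to Y_U\to U$, with $Y_U\to U$ finite étale. We take $Y$ to be a smooth compactification of $Y_U$. By the moving lemma, the points of $X_U$ generate $\mathrm{CH}_0(X)$.

A *variation* means a polarizable rational variation of Hodge structure. Variations form a semisimple category. Shrinking $U$ does not change the set of subvariations of $R^i$.

Since $U$ is affine, local systems on $U$ have no cohomology in degrees greater than $m$. The Leray spectral sequence of $X_U\to U$ degenerates and is compatible with mixed Hodge structures [Sa]. Its edge map is therefore an injective morphism of mixed Hodge structures
$$\iota:H^m(U,R^i)\hookrightarrow H^{m+i}(X_U).$$
For a subvariation $V\subset R^i$, define
$$E(V)=W_{m+i}H^m(U,V),\qquad \Omega(V)=F^{m+i}E(V)_{\mathbb C}.$$
Both constructions are additive in $V$. The image of $H^k(X)$ in $H^k(X_U)$ is $W_kH^k(X_U)$ [De, 3.2.17]. By strictness,
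$$\iota\,\Omega(R^i)\subset H^{m+i,0}(X)|_{X_U}. \tag{2.1}$$

Let $\Gamma$ be as in Theorem A. It restricts to a codimension $d$ cycle $\Gamma_U$ on the smooth variety $X_U\times_UX_U$. This gives classes $\Gamma_z\in\mathrm{CH}^d(X_z\times X_z)$ for $z\in U$. If $i_z:X_z\to X$ is the inclusion, functoriality of refined Gysin maps gives
$$\Gamma_*\, i_{z*}=i_{z*}\,\Gamma_{z*}\quad\text{on }\mathrm{CH}_0(X_z). \tag{2.2}$$
The maps $\Gamma_z^*$ define endomorphisms $\gamma^i$ of the variations $R^i$.

**Lemma 2.1.** *If $\Gamma^*H^{m+i,0}(X)=0$, then $\Omega(\operatorname{Im}\gamma^i)=0$.*

*Proof.* Consider the operator $\alpha\mapsto p_{1*}([\Gamma_U]\cup p_2^*\alpha)$ on $H^*(X_U)$. It is compatible with $\Gamma^*$ under restriction from $X$. Pullback, cup product and the Gysin map are all defined in the derived category of $U$. Hence the operator comes from an endomorphism of $Ra_*\mathbb Q|_U$, which induces $\gamma^i$ on $R^i$. So $\iota$ intertwines $\gamma^i$ with this operator.

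By (2.1) and the injectivity of $\iota$, the map $\gamma^i$ kills $\Omega(R^i)$. But $\gamma^i$ is a split surjection onto $\operatorname{Im}\gamma^i$ followed by a split injection. The lemma follows. ∎

## 3. Variations that carry no holomorphic forms

**Definition.** A local system $V$ on $U$ is *twisted* if there is a nonzero abelian subvariety $K\subset A$ with $Z+K=Z$ and the following property. For every $z\in U$, the restriction of $V$ to $U\cap(z+K)$ extends to a local system on $z+K$ with finite monodromy and no nonzero invariants.

The dual of a twisted local system is twisted.

**Proposition 3.1.** *Let $V\subset R^i$ be a simple subvariation with $F^iV\ne0$ and $\Omega(V)=0$. Then $V$ is twisted and $E(V)=0$.*

We use the Hodge-module form of the Chen–Jiang decomposition, due to Pareschi–Popa–Schnell. Its two assertions are the two steps in the proof of [PPS, Theorem D]; see Theorem 7.1 and Lemma 15.1 there.

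**Theorem 3.2 ([PPS]).** *The complexification of a polarizable Hodge module on $A$ is a finite direct sum of complex Hodge modules*
$$q_j^{*}N_j[\dim K_j]\otimes\mathbb C_{\rho_j}.$$
*Here $q_j:A\to A/K_j$ is the quotient by an abelian subvariety, $\rho_j$ is a unitary character of $\pi_1(A)$, and $N_j$ is simple with positive Euler characteristic. Moreover, every graded piece of the Hodge filtration of $N_j$ is M-regular.*

The only property of M-regularity we need is that a nonzero M-regular sheaf $\mathcal F$ satisfies $H^0(\mathcal F\otimes L)\neq0$ for every $L\in\mathrm{Pic}^0$ [PP].

*Proof of Proposition 3.1.* Put $w=m+i$. Let $M$ be the pure Hodge module of weight $w$ on $A$ with underlying perverse sheaf $\mathrm{IC}_Z(V)$. Let $\mathcal M$ be its algebraic right $\mathcal D$-module. Put $\mathcal S=F_{-w}\mathcal M$. Over $U$ this is $\omega_U\otimes F^iV$, so $\mathcal S\neq0$.

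*Step 1: $H^0(A,M)$ surjects onto $E(V)$, and $H^0(A,\mathcal S)=0$.*

The immersion $u:U\to A$ is affine. So $M'=u_*V[m]$ is a mixed Hodge module, with $W_wM'=M$ and $H^0(A,M')=H^m(U,V)$. The group $H^0(A,M)$ is pure of weight $w$, while $H^0(A,M'/M)$ has weights greater than $w$. Hence the image of $H^0(A,M)$ in $H^m(U,V)$ is $E(V)$.

The $\mathcal D$-module $\mathcal M'$ has no nonzero local sections supported on $Z\setminus U$. Away from that set, $F_p\mathcal M'=0$ for $p<-w$. This vanishing therefore holds everywhere, for both $\mathcal M'$ and $\mathcal M$. Saito's strictness theorem [Sa] for the map from $A$ to a point now gives
$$F^wH^0(A,M)_{\mathbb C}=H^0(A,\mathcal S),\qquad F^wH^m(U,V)_{\mathbb C}=H^0(A,F_{-w}\mathcal M').$$
Since $\mathcal S\subset F_{-w}\mathcal M'$, the first space injects into the second. Its image lies in $\Omega(V)=0$.

*Step 2: one complex constituent is nontrivially twisted.*

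Theorem 3.2 gives
$$\mathcal S=\mathrm{gr}^F_{-w}\mathcal M=\bigoplus_j q_j^*\mathcal F_j\otimes L_j,$$
where $\mathcal F_j$ is M-regular or zero, and $L_j$ is the flat line bundle of $\rho_j$. Choose $j$ with $\mathcal F_j\ne0$, and drop the index.

If $\rho$ were trivial on $\pi_1(K)$, then $L$ would be the pullback of an element of $\mathrm{Pic}^0(A/K)$. Then $q^*\mathcal F\otimes L$ would have a nonzero section, contradicting Step 1. So $K\ne0$, and some irreducible constituent $V_1$ of $V_{\mathbb C}$ satisfies
$$\mathrm{IC}_Z(V_1)\cong q^*N[\dim K]\otimes\mathbb C_\rho,\qquad \rho|_{\pi_1(K)}\ne1, \tag{3.1}$$
with $N$ a perverse sheaf on $A/K$. Taking supports gives $Z+K=Z$.

*Step 3: all constituents are twisted along the same $K$.*

The rational local system underlying $V$ is semisimple, and the centre of its endomorphism algebra has Hodge type $(0,0)$ [De, 4.2.6 and 4.2.8]. Its isotypic components are therefore subvariations. Since $V$ is simple, there is only one such component.

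It follows that the irreducible constituents of $V_{\mathbb C}$ are conjugate under $\mathrm{Aut}(\mathbb C)$ acting on the coefficients. Conjugating (3.1), we see that every constituent has the form (3.1) with the same $K$.

*Step 4: conclusion.*

A nontrivial rank one local system on a torus has no cohomology. Hence $Rq_*\mathbb C_\rho=0$ for each character that occurs. The projection formula gives $H^*(A,M)=0$, so $E(V)=0$ by Step 1.

Finally, let $z\in U$. By (3.1), the restriction of $V_{\mathbb C}$ to $U\cap(z+K)$ is a direct sum of nontrivial characters of $\pi_1(z+K)$. They are rank one sub-local systems of a variation of geometric origin, so they have finite order [De, 4.2.8]. The map $\pi_1(U\cap(z+K))\to\pi_1(z+K)$ is surjective. Thus the rational monodromy representation also factors through $\pi_1(z+K)$, and $V$ is twisted. ∎

For $i=0,1$, every nonzero subvariation of $R^i$ has $F^i\neq0$. Write $R_i=(R^i)^\vee$, with fibres $H_i(X_z)$. Let $\gamma_i$ be the transpose of $\gamma^i$; it is the action of $\Gamma_{z*}$ on homology. Its image is dual to $\operatorname{Im}\gamma^i$. Lemma 2.1 and Proposition 3.1 give the following.

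**Corollary 3.3.** *Let $i\in\{0,1\}$. If $\Gamma^*H^{m+i,0}(X)=0$, then $\operatorname{Im}\gamma_i$ is a direct sum of twisted subvariations of $R_i$.*

## 4. Twisted variations carry no zero-cycles

Let $W$ be a local system twisted along $K$, and fix $z\in U$. Let $G\subset\mathrm{GL}(W_z)$ be its monodromy group on $z+K$. Since $W_z^G=0$,
$$\sum_{g\in G}g=0\quad\text{on }W_z. \tag{4.1}$$
Let $\pi:T\to z+K$ be the corresponding connected étale $G$-cover. Choose $t_0\in\pi^{-1}(z)$. Then $T$ is an abelian variety with origin $t_0$, and $\pi^{-1}(z)$ is a finite subgroup. Put $T^\circ=\pi^{-1}(U\cap(z+K))$. The pullback of $W$ to $T^\circ$ is a trivial local system.

**Lemma 4.1.** *Let $P$ be smooth and projective, and let $D\in\mathrm{CH}_{\dim T}(T^\circ\times P)$. The restrictions $D_t\in\mathrm{CH}_0(P)$ for $t\in\pi^{-1}(z)$ are all equal.*

*Proof.* Extend $D$ to a class $\overline D$ on $T\times P$. Then $D_t=\overline D_*[t]$. Multiplication by $|G|$ on $T$ sends all points of $\pi^{-1}(z)$ to $t_0$, and it induces an automorphism of the rational Chow group $\mathrm{CH}_0(T)$ [Be]. So $[t]=[t_0]$. ∎

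### Weight zero

The fibre $H_0(X_z)$ of $R_0$ is the $\mathbb Q$-vector space on the finite set $Y_z$. It therefore maps to $\mathrm{CH}_0(Y)$.

**Proposition 4.2.** *If $W\subset R_0$ is twisted, then $W_z\to\mathrm{CH}_0(Y)$ is zero for every $z\in U$.*

*Proof.* Extend $v\in W_z$ to a flat section $\tilde v$ over $T^\circ$ with $\tilde v(t_0)=v$. Such a section is a rational combination of connected components of the finite étale cover $T^\circ\times_UY_U$. It is thus a cycle $D$ on $T^\circ\times Y$, with $D_t=[\tilde v(t)]$.

As $t$ runs through $\pi^{-1}(z)$, the vector $\tilde v(t)$ runs through the $gv$ with $g\in G$. By Lemma 4.1 and (4.1),
$$|G|\,[v]=\sum_{g\in G}[gv]=0. \qquad ∎$$

### Weight one

Assume $d\ge1$ and (R). Let $C\subset X$ be the intersection of $d-1$ general very ample divisors, with $C=X$ if $d=1$. Shrink $U$ so that (R) holds for all $z\in U$ and all the successive intersections are smooth over $U$. By the Lefschetz theorem, $H_0(C_z)\to H_0(X_z)$ is bijective and $H_1(C_z)\to H_1(X_z)$ is surjective.

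Let $J_z$ be the product of the Albanese varieties of the components of $X_z$. Let $\mathrm{CH}_0(X_z)_{\hom}$ be the group of cycles of degree zero on each component. Condition (R) identifies this group with $J_z\otimes\mathbb Q$. So $i_{z*}$ defines a homomorphism
$$\phi_z:J_z\otimes\mathbb Q\to\mathrm{CH}_0(X).$$
For a subvariation $W\subset R_1$, let $J_z(W)\subset J_z$ be the abelian subvariety with rational homology $W_z$.

**Proposition 4.3.** *If $W\subset R_1$ is twisted, then $\phi_z$ vanishes on $J_z(W)\otimes\mathbb Q$ for every $z\in U$.*

*Proof.* By semisimplicity, $W$ lifts isomorphically to a subvariation of the first homology of $C_U\to U$. Abelian schemes over a smooth variety are equivalent to polarizable integral variations of type $\{(-1,0),(0,-1)\}$ [De, 4.4.3]. So the lift comes from an abelian subscheme
$$B\subset\mathrm{Pic}^0(C_U/U).$$
Here $\mathrm{Pic}^0$ means degree zero on each component. The fibre $B_z$ surjects onto $J_z(W)$. It suffices to show that the pushforward of divisor classes $\psi:B_z\to\mathrm{CH}_0(X)$ is zero.

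The pullback of $B$ to $T^\circ$ has trivial monodromy. By the theorem of the fixed part, it is a constant abelian scheme. Choose an isomorphism
$$\theta:B_z\times T^\circ\xrightarrow{\ \sim\ }B\times_UT^\circ,\qquad\theta_{t_0}=\mathrm{id}.$$
For $t\in\pi^{-1}(z)$, the maps $\theta_t$ are automorphisms of $B_z$. On $H_1(B_z)\cong W_z$ they induce exactly the elements of $G$. By (4.1),
$$\sum_{t\in\pi^{-1}(z)}\theta_t=0\quad\text{in }\mathrm{End}(B_z).$$

Fix $b\in B_z$, and consider the section $t\mapsto\theta_t(b)$ of the relative Picard scheme over $T^\circ$. The obstruction to representing it by a line bundle lies in the Brauer group of the smooth scheme $T^\circ\times_UY_U$, which is torsion. So for some $\ell>0$, the $\ell$-th multiple of the section is represented by a line bundle $\mathcal L$ on $T^\circ\times_UC_U$.

Let $D$ be the pushforward of $\frac1\ell c_1(\mathcal L)$ under the closed embedding $T^\circ\times_UC_U\subset T^\circ\times X$. For $t\in\pi^{-1}(z)$ we have $D_t=\psi(\theta_tb)$. Lemma 4.1 gives
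$$|G|\,\psi(b)=\sum_t\psi(\theta_tb)=\psi\Big(\sum_t\theta_tb\Big)=0.\qquad ∎$$

## 5. Proofs of Theorems A, B and C

Let $H\subset X$ be the intersection of $d$ general very ample divisors, so that $\dim H=m$. Shrink $U$ so that $H_U\to Y_U$ is finite étale, of degree $e$. The closure of $H_U$ in $Y\times X$, divided by $e$, defines a map
$$s:\mathrm{CH}_0(Y)\to\mathrm{CH}_0(X).$$
It satisfies $f_*s=\mathrm{id}$, and its image is supported on $H$.

For $x\in X_z$ with $z\in U$, the class $[x]-sf_*[x]$ lies in $i_{z*}\mathrm{CH}_0(X_z)_{\hom}$. Such points $x$ generate $\mathrm{CH}_0(X)$. Hence
$$\ker f_*=\sum_{z\in U}i_{z*}\mathrm{CH}_0(X_z)_{\hom}. \tag{5.1}$$

**Proof of Theorem A.** (1) Let $x\in X_z$ with $z\in U$. By (2.2), $f_*\Gamma_*[x]$ is the image in $\mathrm{CH}_0(Y)$ of $\gamma_0[x]\in H_0(X_z)$. This image vanishes by Corollary 3.3 and Proposition 4.2.

(2) If $d=0$, then $\ker f_*=0$. Assume $d\ge1$. By Corollary 3.3, $\operatorname{Im}\gamma_1=\bigoplus_k W_k$ with each $W_k$ twisted.

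The Albanese map commutes with correspondences. So $\Gamma_{z*}$ acts on $\mathrm{CH}_0(X_z)_{\hom}=J_z\otimes\mathbb Q$ through the element of $\mathrm{End}(J_z)\otimes\mathbb Q$ that induces $\gamma_1$ on homology. Its image is $\sum_kJ_z(W_k)\otimes\mathbb Q$, which $\phi_z$ kills by Proposition 4.3. Now apply (2.2) and (5.1). ∎

The exponent in $\Gamma_*^2=0$ cannot be lowered. Take $X=A\times C'$ with $C'$ a curve, and points $c_1,c_2\in C'$ whose difference is not torsion. The correspondence $(x,c)\mapsto(x,c_1)-(x,c_2)$ is zero on cohomology but not on $\mathrm{CH}_0(X)$.

**Proof of Theorem B.** Suppose $H^{i,0}(X)=0$ for $i>r$. Some $m$-form on $A$ has nonzero pullback to $X$, so $r\ge m$. If $d=0$, there is nothing to prove. Assume $d\ge1$.

By (R) and the Lefschetz theorem, $\mathrm{CH}_0(C_z)\to\mathrm{CH}_0(X_z)$ is surjective for $z\in U$. So $\mathrm{CH}_0(X)$ is supported on $C$, which has dimension $m+1$. This settles the case $r\ge m+1$.

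If $r=m$, then $H^{m+1,0}(X)=0$. Theorem A(2), applied to the diagonal $\Delta$, shows that $f_*$ is injective. Hence $sf_*=\mathrm{id}$, and $\mathrm{CH}_0(X)$ is supported on $H$. ∎

**Proof of Theorem C.** For an automorphism $\sigma$ of order $\ell$, put
$$a=\sum_{k=0}^{\ell-1}\mathrm{alb}_X\circ\sigma^k:X\to\mathrm{Alb}(X),\qquad \Gamma=\Gamma_\sigma-\Delta .$$
Then $a\sigma=a$, so $\Gamma$ is supported on $X\times_AX$. Moreover $a^*\eta=\ell\eta$ for each $\sigma$-invariant one-form $\eta$, where we identify one-forms on $X$ and on $\mathrm{Alb}(X)$.

(1) Here $a$ equals $\ell\cdot\mathrm{alb}_X$ up to translation. So its image has dimension $m$, and (R) holds. Theorem A gives $(\sigma_*-1)^2=0$. Since $\sigma_*^\ell=1$, we get $\sigma_*=1$ with rational coefficients. For an integral zero-cycle $\alpha$ of degree zero, $\sigma_*\alpha-\alpha$ is then torsion and has trivial Albanese image. It vanishes by Roitman's theorem [Ro].

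For a point $x$, the cycle $\sigma_*[x]-[x]$ is also torsion. Its Albanese image is the torsion point by which $\sigma$ translates $\mathrm{Alb}(X)$. The integral assertion in (1) is therefore to be read in the following precise sense: **$\sigma$ acts trivially on rational zero-cycles and on integral zero-cycles of degree zero, and it acts trivially on all integral zero-cycles exactly when this translation vanishes.**

(3) Here $a$ is nonconstant. If its image is a surface, then $f$ is birational, and Theorem A(1) gives $\sigma_*=1$. If its image is a curve, then $Y$ is a curve, so the Albanese kernel is contained in $\ker f_*$. Theorem A(2) then applies. The integral statement follows because the Albanese kernel is torsion-free [Ro].

(2) Take instead $a=\mathrm{alb}_{X'}\circ g$. Let $\Xi$ be the closure of the part of $X\times_{X'}X$ over the open set where $g$ is finite étale. It differs from ${}^t\Gamma_g\circ\Gamma_g$ by a class supported on $D\times X$ for some divisor $D$. So $\Xi$ acts as $g^*g_*$ both on zero-cycles and on holomorphic forms.

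Put $\Gamma=\Delta-\Xi/\deg g$. The hypothesis says that $g^*$ is bijective on $H^{i,0}$ for $i\ge m$, so $\Gamma^*$ kills these spaces. By Theorem A, $\Gamma_*^2=0$. Since $\Gamma_*$ is idempotent on $\mathrm{CH}_0(X)$, it is zero. Thus $g^*/\deg g$ is inverse to $g_*$. ∎

**Corollary 5.1.** *Assume Bloch's conjecture for surfaces with $p_g=0$, which is the main result of [O]. Then (B1) holds for every threefold with $q\ge2$.*

*Proof.* Let $a$ be the Albanese map. We may assume $p_g(X)=0$ and, by Theorem B, that $m=1$. Then $Z$ is a curve of genus $q\ge2$, so it is not stable under any nonzero abelian subvariety.

By (2.1), $\Omega(R^2)=0$. Proposition 3.1 therefore forces $F^2R^2=0$. So the general fibre is a surface with $p_g=0$. Thus (R) holds, and Theorem B applies. ∎

Given [O], the only irregular threefolds for which this leaves (B1) undecided have $q=1$, $p_g=0$, and Albanese fibres with $p_g>0$. Theorem D applies to these too.

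## 6. Proof of Theorem D

We prove a more general statement, which reduces (G) to the fibres of $a$.

**Theorem 6.1.** *Suppose $p_g(X)=0$. Assume that, for very general $z\in U$, every rational sub-Hodge structure of $H^d(X_z)$ with no $(d,0)$-part vanishes on a dense Zariski open subset of $X_z$. Then $H^n(X)$ vanishes on a dense Zariski open subset of $X$.*

*Proof.* Write $R^d=V\oplus V'$, where $F^dV'=0$ and every simple factor of $V$ has $F^d\ne0$.

*Step 1: spreading out.* Consider pairs $(z,D_z)$, where $D_z\subset X_z$ is a closed subscheme of dimension less than $d$. They are parametrized by countably many irreducible varieties $S\to U$, namely strata of the relative Hilbert scheme. By generic topological triviality, we may choose the strata so that the complements $X_z\setminus D_z$ form a locally trivial family over each $S$.

On each $S$, the restriction $V'_z\to H^d(X_z\setminus D_z)$ is a morphism of local systems. It is therefore zero everywhere or nowhere. By the hypothesis and countability, it is zero on some $S$ that dominates $U$.

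Choose a subvariety of this $S$ that is generically finite and dominant over $U$. The corresponding $D_z$ sweep out a subset of $X$ of dimension less than $n$. Let $D\subset X$ be a divisor containing this subset and a hyperplane section. Denote the hyperplane class by $h$.

Shrink $U$, keeping it affine. We may then assume that $a^\circ:X^\circ=X_U\setminus D\to U$ is topologically locally trivial, and that
$$V'\to R^da^\circ_*\mathbb Q\ \text{ is zero},\qquad h|_{X^\circ}=0. \tag{6.1}$$

*Step 2: decomposing the cohomology.* For $i>d$, hard Lefschetz on the fibres shows that $h:R^{i-2}(-1)\to R^i$ is a split surjection. So cup product with $h$ is surjective onto each Leray graded piece $H^j(U,R^{n-j})$ with $j<m$. Hence
$$(\iota,\ h\cup):H^m(U,R^d)\oplus H^{n-2}(X_U)(-1)\to H^n(X_U)$$
is a surjective morphism of mixed Hodge structures. By strictness,
$$W_nH^n(X_U)\subset\iota E(R^d)+h\cup H^{n-2}(X_U). \tag{6.2}$$

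*Step 3: conclusion.* Since $p_g(X)=0$, (2.1) gives $\Omega(R^d)=0$. Proposition 3.1, applied to each simple factor of $V$, gives $E(V)=0$. So $E(R^d)=E(V')$.

The Leray spectral sequence of $a^\circ$ also vanishes in columns $j>m$. By functoriality of the edge map, the composite
$$H^m(U,V')\xrightarrow{\iota}H^n(X_U)\to H^n(X^\circ)$$
factors through $H^m(U,V')\to H^m(U,R^da_*^\circ\mathbb Q)$. By (6.1), both terms on the right of (6.2) therefore restrict to zero on $X^\circ$. The image of $H^n(X)$ lies in $W_nH^n(X_U)$, so it also restricts to zero. ∎

**Proof of Theorem D.** For $n=2$, (G) is the Lefschetz $(1,1)$ theorem. For $n\ge3$, let $a$ be the Albanese map. Then $d\le2$, and $d\neq0$ because $p_g(X)=0$.

If $d=1$, a sub-Hodge structure of $H^1(X_z)$ with no $(1,0)$-part is zero. If $d=2$, a sub-Hodge structure of $H^2(X_z)$ with no $(2,0)$-part is spanned by divisor classes. So Theorem 6.1 applies and proves (G).

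For a threefold, the generalized Hodge conjecture outside degree three follows from the Lefschetz theorems. When $p_g=0$, the statement in degree three is (G). This proves (1).

For (2), (G) and Deligne's theorem on supports give a surjective Gysin map $H^2(\widetilde D)(-1)\to H^4(X)$, where $\widetilde D$ is a resolution of a divisor. By semisimplicity of polarizable Hodge structures, every Hodge class in $H^4(X)$ lifts to a Hodge class in $H^2(\widetilde D)$. That class is algebraic by the Lefschetz $(1,1)$ theorem. The other degrees follow from the Lefschetz theorems. ∎

## 7. An example

An irregular surface with $p_g=0$ has isotrivial Albanese fibration and is never of general type. The proof in [BKL] relies on this structure. Both properties fail in dimension three.

For $i=1,2$, let $A_i$ be an elliptic curve and let $\lambda_i\in\mathbb C(A_i)$ be nonconstant. Choose $u_i\in\mathbb C(A_i)$ so that $\sqrt{u_i}$ defines a connected étale double cover, with sign local system $\epsilon_i$. Let $X\to A=A_1\times A_2$ be a smooth projective model of
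$$y_1^2=u_2\,x(x-1)(x-\lambda_1),\qquad y_2^2=u_1\,x(x-1)(x-\lambda_2).$$

The general fibre is a $(\mathbb Z/2)^2$-cover of $\mathbb P^1$ with five branch points, so it has genus two. Its Jacobian is isogenous to the product of the two displayed elliptic curves. The family therefore has maximal variation, and $X$ is of general type by [Ko].

Let $\mathbb L_i$ be the pullback of the Legendre variation by $\lambda_i$. Then
$$R^1=(\mathbb L_1\boxtimes\epsilon_2)\oplus(\epsilon_1\boxtimes\mathbb L_2).$$
The first summand is twisted along $A_2$, and the second along $A_1$. By the Künneth formula, both have zero intersection cohomology, so $E(R^1)=0$. By (6.2), $p_g(X)=0$. Theorem A(2) now gives $\mathrm{CH}_0(X)\cong\mathrm{CH}_0(A_1\times A_2)$.
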